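# Conservation at infinity and uniqueness of the Yamabe flow on open manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the orientable open manifolds of dimension at least three on which complete Yamabe flows are unique. They are exactly the three-manifolds that contain no infinite binary tree of spheres. On these, which include $\mathbb R^3$, uniqueness holds without any assumption on curvature or growth and extends to instantaneously complete flows.

## 1. Introduction

On a noncompact manifold a diffusion equation can have several solutions with the same initial value, because heat may enter from infinity. For the heat equation, Khasminskii's criterion says that bounded solutions are unique if and only if the manifold is stochastically complete, see [Gri]. Masamune and Schmidt [MS] extended this to the operators $\rho^{-1}(\Delta-V)$ with $V\geq0$, for which stochastic completeness is replaced by a generalized conservation property. Geodesic completeness implies neither property.

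Geometry provides a nonlinear equation of the same form. If $g_0$ is a metric with scalar curvature $R$ on a three-manifold, then $g(t)=u^4g_0$ solves the *Yamabe flow* $\partial_tg=-R_g\,g$ if and only if
$$\partial_tu=2u^{-4}\big(\Delta-\tfrac18R\big)u .$$
Here the potential has no sign and the density depends on the solution. Grillo, Ishige and Muratori [GIM] showed that Khasminskii's criterion persists for fast diffusion equations without potential; see [BHSW] for graphs with killing. One might therefore expect uniqueness of the Yamabe flow to require a bound on the geometry at infinity.

On surfaces it does not. Topping [Top] proved that a flow which is complete at positive times is determined by its initial metric. In higher dimensions the known results concern special conformal classes. The class of Euclidean space is covered by Herrero and Pierre [HP]. Schulz [Sch1, Sch2] treated rotationally symmetric flows in the class of hyperbolic space and flows starting at the hyperbolic metric, and he conjectured uniqueness for all instantaneously complete flows in that class. In [Sch3] the same question is left open for complements of submanifolds of closed manifolds.

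The goal of this paper is to show that the answer depends only on dimension and topology. In Theorem 3.3 we extend Topping's theorem to all orientable three-manifolds without a *tree of spheres*. These include all with $\pi_2=0$ and all with finitely generated second homology, so Schulz's conjecture holds in dimension three. If the initial metric is complete, we assume nothing about the flow at positive times, although that metric may be stochastically incomplete. Theorem 3.4 contains the converse. Every other orientable open three-manifold, and every open manifold of dimension at least four, carries a complete metric from which a continuum of complete flows start.

As an application we obtain the conformal Schwarz lemma under a lower bound on scalar curvature alone. It gives uniqueness for the Yamabe problem of negative type.

The proof reduces the parabolic problem to an elliptic Liouville theorem, which we prove with the level set method of Stern [Ste]. This method was applied to Green functions of open three-manifolds by Munteanu and Wang [MW1, MW2], and to equations with gradient terms by Hirsch, Kazaras and Khuri [HKK]. The idea that large positive scalar curvature can substitute for completeness comes from the band estimates of Gromov [Gro] and the shielding theorem of [LUY]. We use a test function whose killing rate vanishes with its gradient, so that the topology of its level sets can be controlled.

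We do not study existence of flows. For nonorientable three-manifolds our results give a sufficient condition only, by passing to the orientation cover.

## 2. Preliminaries

Throughout, $M$ is a smooth connected noncompact manifold without boundary. We fix an exhaustion by compact connected smooth domains $M_j\subset\operatorname{int}M_{j+1}$ such that each component of $M\setminus M_j$ has noncompact closure and connected boundary. Standard local results are collected in Appendix A.

### 2.1. Subsolutions and the conformal Laplacian

Subsolutions are nonnegative and locally Lipschitz, and inequalities for them hold in the sense of distributions. If $f(0)=0$, it suffices to check $\Delta y\geq f(y)$ on $\{y>0\}$.

A metric is stochastically incomplete if and only if $\Delta z=z$ has a solution with $0<z\leq1$ and $\sup z=1$. This is equivalent to the existence of a nontrivial bounded subsolution, see [Gri].

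In dimension three we let $L=L_g=-8\Delta+R_g$. For smooth $\varphi>0$ we have
$$R_{\varphi^4g}=\varphi^{-5}L_g\varphi,\qquad L_{\varphi^4g}(z/\varphi)=\varphi^{-5}L_gz .$$
We denote by $\mathcal S(g)$ the set of all $z\geq0$ with $Lz+z^5\leq0$. Thus $\mathcal S(\varphi^4g)=\varphi^{-1}\mathcal S(g)$. The set $\mathcal S(g)$ has a largest element $\Phi$. Either $\Phi=0$, or $\Phi$ is smooth and positive and $\Phi^4g$ has scalar curvature $-1$, see Lemma A.1.

### 2.2. Yamabe flows

A Yamabe flow is a solution of $\partial_tg=-R_g\,g$ that is smooth on $M\times[0,T]$. It is *complete* if every $g(t)$ is complete. We call it *initially complete* if
$$\inf\{t\mid g(t)\text{ is complete}\}=0 .$$
This covers all flows with complete initial metric and all instantaneously complete flows. In dimension three, $g(t)=u^4g_0$ is a Yamabe flow if and only if
$$\partial_tu^5=-\tfrac54L_{g_0}u.\tag{2.1}$$

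### 2.3. Trees of spheres

For each finite word $\omega$ in the letters $0,1$ let $B_\omega$ be $\mathbb S^3$ with four disjoint open balls removed. Glue one boundary sphere of each of $B_{\omega0}$ and $B_{\omega1}$ to two boundary spheres of $B_\omega$, using no sphere twice. We call the resulting manifold with boundary $Y$.

**Definition 2.1.** A three-manifold *contains a tree of spheres* if it contains a properly embedded copy of $Y$.

Suppose that $(S_\omega)$ are disjoint cooriented two-spheres in $M$, and that the positive side of each $S_\omega$ is joined by arcs to the negative sides of $S_{\omega0}$ and $S_{\omega1}$. If the arcs are disjoint, their interiors miss the spheres, and the whole family is locally finite, then a regular neighborhood of the union is a tree of spheres.

**Remark.** The spheres along which $B_1,B_{01},B_{001},\dots$ are attached to their predecessors are independent in $H_2(M;\mathbb Z_2)$. Indeed, each is crossed once by a proper line in $Y$ that misses the others. Hence there is no tree of spheres if $\pi_2(M)=0$ or $\dim H_2(M;\mathbb Z_2)<\infty$. There is also none in a domain of $\mathbb S^3$ whose complement has countably many components, since different infinite words lead to different components.

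## 3. Uniqueness of the Yamabe flow: comparison and characterization

The following Liouville theorem carries the weight of the paper. It is proven in Section 5. The metric in it need not be complete.

**Theorem 3.1.** *Let $M$ be an orientable three-manifold without a tree of spheres. Let $g$ be a metric with $R\geq-1$ such that $(2+R)^{4/5}g$ is complete. Then every $z\in\mathcal S(g)$ satisfies $z\leq1$.*

The exponent $4/5$ lets us pass from this statement to complete metrics of arbitrary curvature.

**Lemma 3.2.** *Let $M$ be as in Theorem 3.1, let $u^4g_0$ be an initially complete Yamabe flow and let $\Phi=\max\mathcal S(g_0)$. Then $u(t)\geq t^{1/4}\Phi$.*

*Proof.* It suffices to treat flows with complete initial metric, because we can start at complete times that tend to zero. By conformal covariance we may assume $u(0)=1$.

Fix $j$ and let $0<\delta<\min_{M_{j+1}\times[0,T]}u$. By Lemma A.2 there is a solution $u_j\leq u$ of (2.1) on $M_{j+1}$ with boundary value $\delta$ and with $u_j(0)=1$ on $M_j$. For $a>1$ the function $a^{-1/4}u_j(at)$ is a solution with smaller initial and boundary values. Hence $t^{-1/4}u_j(t)$ is nonincreasing, which is the scaling argument of [BC]. This means
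$$Lu_j(t)\geq-t^{-1}u_j(t)^5 .$$

Fix $t>0$ and let $W_j=\frac54\int_0^tu_j$ and $W=\frac54\int_0^tu$. On $M_j$ we have $LW_j=1-u_j(t)^5$. For $\varepsilon>0$ and $\mu=t^{-1}+\varepsilon$, the function $u_j(t)+\varepsilon W_j$ is therefore a supersolution of
$$Lw+\mu w^5=\varepsilon\tag{3.1}$$
on $M_j$. Since $0$ is a subsolution, (3.1) has a solution on $M_j$ between $0$ and $u(t)+\varepsilon W$. A subsequence converges to a smooth solution $w$ on $M$ with the same bounds. By (3.1) it cannot have a zero.

The metric $\hat g=\mu w^4g_0$ has scalar curvature $\hat R=-1+\varepsilon\mu^{-1}w^{-5}$. Thus $(2+\hat R)^{4/5}\hat g$ dominates a constant multiple of $g_0$ and is complete. Theorem 3.1 gives
$$\Phi\leq\mu^{1/4}w\leq\mu^{1/4}(u(t)+\varepsilon W).$$
Letting $\varepsilon\to0$ finishes the proof. ∎

**Theorem 3.3 (Comparison principle).** *Let $M$ be an orientable three-manifold without a tree of spheres. Let $g_1,g_2$ be Yamabe flows on $M\times[0,T]$ in the same conformal class, and let $g_2$ be initially complete. If $g_1(0)\leq g_2(0)$, then $g_1(t)\leq g_2(t)$ for all $t$.*

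*Proof.* Write $g_i=u_i^4g_0$ and put $d=(u_1-u_2)_+$ and $e=(u_1^5-u_2^5)_+$. Kato's inequality gives $\frac45\partial_te\leq-Ld$. Let
$$Z=\int_0^T(t^{-1/2}-T^{-1/2})\,d(t)\,dt .$$
Since $e=O(t)$ locally uniformly, integration by parts in time yields
$$-LZ\geq\frac25\int_0^Tt^{-3/2}e(t)\,dt.\tag{3.2}$$

We use two lower bounds for $e$. The first is $e\geq d^5$. Hölder's inequality shows
$$Z^5\leq\Big(\int_0^Tt^{-1/4}dt\Big)^4\int_0^Tt^{-3/2}d(t)^5\,dt .$$
Hence $aZ\in\mathcal S(g_0)$ for some $a>0$, and so $aZ\leq\Phi$. If $\Phi=0$, we are done.

Otherwise we use $e\geq5u_2^4d\geq5t\Phi^4d$, which follows from Lemma 3.2. With (3.2) it gives $-LZ\geq2\Phi^4Z$. In the metric $\Phi^4g_0$, whose scalar curvature is $-1$, the function $y=aZ/\Phi$ thus satisfies
$$0\leq y\leq1,\qquad8\Delta y\geq y .$$
The function $z=1+y^{30}$ takes values in $[1,2]$, and so $8\Delta z\geq30(z-1)\geq z^5-z$. Therefore $z\Phi\in\mathcal S(g_0)$. The maximality of $\Phi$ forces $y=0$, and hence $d=0$. ∎

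**Remark.** The last step verifies Khasminskii's criterion for the metric $\Phi^4g_0$. Integrating in time to reach an elliptic inequality parallels the passage from the semigroup to the resolvent in [MS] and its nonlinear version in [GIM]. A lower bound by the expanding solution $t\Phi^4g_0$ is also the key to uniqueness in [Top] and [Sch1]. For hyperbolic space this bound is conjectured in [Sch1].

**Theorem 3.4.** *Let $\dim M=n\geq3$, and let $M$ be orientable if $n=3$. The following assertions are equivalent.*

1. *$n=3$ and $M$ contains no tree of spheres.*
2. *Any two initially complete Yamabe flows on $M\times[0,T]$ with the same initial metric coincide.*
3. *Any two Yamabe flows on $M\times[0,T]$ with the same complete initial metric coincide.*
4. *Any two complete Yamabe flows on $M\times[0,T]$ with the same initial metric of bounded scalar curvature coincide.*

*Here $T>0$ is arbitrary.*

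*Proof.* (1) ⇒ (2) follows from Theorem 3.3, and (2) ⇒ (3) ⇒ (4) is clear. If (1) fails, then Lemmas 6.3, 6.2 and 6.1, applied in this order, show that (4) fails. ∎

## 4. A level set estimate

In this section $N$ is a connected orientable Riemannian three-manifold with nonempty compact boundary. Outside a compact set it consists of finitely many product half-cylinders, at least one, with closed cross sections. The function $k\geq1$ is smooth, equals $1$ on a fixed collar of $\partial N$, and equals a constant $\kappa$ outside a compact set. We assume
$$Q:=R+3k^2\geq k^2,\qquad|\nabla k|\leq10^{-3}Q.\tag{4.1}$$

**Lemma 4.1.** *There is a smooth function $h$ on $N$, with $h=1$ on $\partial N$ and $0<h<1$ elsewhere, that has the following properties.*

- *(a) It decays exponentially along the ends, and $(|\nabla h|+|\nabla^2h|)/h$ is bounded.*
- *(b) $0\leq8\Delta h\leq\min\{k^2h,\,k|\nabla h|\}$.*
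- *(c) $\int_N\min\{k^3h,\,k^2|\nabla h|\}\leq1+8\int_Nk\Delta h$.*

*Proof.* For $0<\delta<1/32$ choose a smooth $\beta\geq0$ on $[0,\infty)$ that vanishes near $0$ and satisfies $\min\{1,s\}-\delta\leq\beta(s)\leq\min\{1,s\}$. Consider
$$8\Delta h=k^2h\,\beta\Big(\frac{|\nabla h|}{kh}\Big),\tag{4.2}$$
where the right side is $0$ for $h\leq0$.

Truncate the cylinders, and prescribe $h=1$ on $\partial N$ and $h=0$ on the new boundary. If $h$ is replaced by $\min\{h,1\}$ in the undifferentiated terms, the right side is bounded and continuous in $(h,\nabla h)$. Schauder's fixed point theorem in $C^1$ then gives a solution. As $|\Delta h|\leq k|\nabla h|$, the strong maximum principle shows $0<h<1$ in the interior. So $h$ solves (4.2) and is smooth there.

Let $x\geq0$ be the axial coordinate on the part of the cylinders where $k=\kappa$. At an interior maximum of $he^{\kappa x/16}$ we would have $|\nabla h|/h=\kappa/16$ and $\Delta h/h\leq\kappa^2/256$. This contradicts (4.2), because $\beta(1/16)>1/32$. Hence $h\leq e^{-\kappa x/16}$.

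Removing the truncation, we obtain a positive solution on $N$ with the same bound. The quotient $\Delta h/h$ is bounded, so Harnack's inequality and the local $W^{2,p}$ and Schauder estimates give (a). Property (b) follows from (4.2). So does (c), with $\delta\int k^3h$ in place of $1$. Our bound on $h$ does not depend on $\delta$, so this term is at most $1$ for small $\delta$. ∎

By (b) the function $h$ satisfies both the maximum and the minimum principle. Where $\nabla h\neq0$ we let $\nu=\nabla h/|\nabla h|$. We write $A$, $H=\operatorname{div}\nu$ and $K$ for the second fundamental form, the mean curvature and the Gauss curvature of $\Sigma_t=\{h=t\}$.

**Lemma 4.2.** *Suppose that for all regular values $t\in(0,1)$*
$$2\pi\chi(\Sigma_t)\leq4\pi+\frac14\int_{\Sigma_t}(H^2+k^2).\tag{4.3}$$
*Then*
$$\int_NQ|\nabla h|+\int_Nk\Delta h\leq C,$$
*where $C$ depends only on the fixed collar of $\partial N$ and its metric.*

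*Proof.* On the collar we have $0\leq h\leq1$ and $0\leq\Delta h\leq1$. Hence $|\nabla h|\leq C$ on $\partial N$. Put
$$dm=|\nabla h|\,d\mathrm{vol},\qquad\psi=|\nabla h|/h,\qquad I=\int k^2\,dm<\infty .$$
We apply the divergence theorem three times. By (a) there are no contributions from infinity.

*Step 1: the inequality of [Ste, HKK].* For $\tau>0$ let $p=(|\nabla h|^2+\tau)^{1/2}$ and $X_\tau=p^{-1}(\nabla^2h(\nabla h)-\Delta h\,\nabla h)$. Bochner's formula gives
$$\operatorname{div}X_\tau=\frac{|\nabla^2h|^2-(\Delta h)^2+\operatorname{Ric}(\nabla h,\nabla h)}{p}-\frac{|\nabla^2h(\nabla h)|^2-\Delta h\,\nabla^2h(\nabla h,\nabla h)}{p^3}.$$
By (a) and (b) this is bounded below by a constant multiple of $-h$, uniformly in $\tau$, and it is nonnegative at critical points. Elsewhere it converges, as $\tau\to0$, to
$$\big(|A|^2+\operatorname{Ric}(\nu,\nu)\big)|\nabla h|+\frac{\big|\nabla^{\Sigma}|\nabla h|\big|^2}{|\nabla h|}-H\Delta h .$$
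On $\partial N$ the normal component of $X_\tau$ has modulus at most $|H_{\partial N}||\nabla h|\leq C$. Fatou's lemma therefore shows that $|A|^2$ is $m$-integrable and that
$$\int\big(|A|^2+\operatorname{Ric}(\nu,\nu)-k|H|\big)\,dm\leq C .$$

By the Gauss equation,
$$|A|^2+\operatorname{Ric}(\nu,\nu)=\tfrac12(R+|A|^2+H^2)-K\geq\tfrac12R+\tfrac34H^2-K .$$
Sard's theorem, the coarea formula, the Gauss–Bonnet theorem and (4.3) give
$$\int K\,dm\leq4\pi+\tfrac14\int(H^2+k^2)\,dm .$$
Using $k|H|\leq\frac14H^2+k^2$ we arrive at
$$\int(H^2+2Q)\,dm\leq C+11\,I.\tag{4.4}$$

*Step 2.* The $C^1$ vector field $\psi\nabla h$ has nonnegative outward flux through $\partial N$. Its divergence is $\psi(2\Delta h-H|\nabla h|)-\psi^2|\nabla h|$, and zero at critical points. Hence $\int\psi^2dm\leq\int\psi(2k+|H|)\,dm$. The Cauchy–Schwarz inequality and (4.4) yield
$$\int\psi^2\,dm\leq\int(8k^2+2H^2)\,dm\leq C+30\,I.\tag{4.5}$$

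*Step 3.* The field $k\nabla h$, together with (4.1) and (4.4), gives
$$\int k\Delta h\leq C+10^{-3}\int Q\,dm\leq C+\tfrac{11}{2000}\,I.\tag{4.6}$$
Distinguishing the cases $\psi\leq8k$ and $\psi>8k$, we find
$$k^2|\nabla h|\leq8\min\{k^3h,\,k^2|\nabla h|\}+\tfrac1{64}\psi^2|\nabla h| .$$
With (c), (4.5) and (4.6) this implies
$$I\leq C+\Big(\frac{64\cdot11}{2000}+\frac{30}{64}\Big)I\leq C+\tfrac56I .$$
So $I\leq C$, and the claim follows from (4.4) and (4.6). ∎

## 5. Proof of the Liouville theorem

In this section $M$ is an orientable three-manifold, $P:=2+R\geq1$, and $P^{4/5}g$ is complete. Hence there is a smooth proper function $\sigma\geq0$ with $|\nabla\sigma|\leq P^{2/5}$.

Let $f(y)=(y+y^5)/8$. We call an open set $U$ *massive* if there is a nontrivial subsolution of $\Delta y\geq f(y)$ on $M$ that vanishes outside $U$. Open supersets of massive sets are massive, and every massive set has a massive component. Moreover, a massive set remains massive when a compact set $E$ is removed. To see this, replace $y$ by $(y-\max_Ey)_+$, which is nontrivial because $y$ has no positive maximum.

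Let $U$ be a component of some $M\setminus M_j$. If an embedded two-sphere $S\subset U$ separates $U$, we denote by $D_S$ the component of $U\setminus S$ that is not adjacent to $\partial U$.

**Lemma 5.1.** *Let $U$ be a massive component of $M\setminus M_j$ in which every embedded two-sphere separates. Then there are spheres $S,S'\subset U$ such that $D_S$ and $D_{S'}$ are massive and have disjoint closures.*

*Proof.* Assume that there are no such spheres, and let $y$ be a subsolution for $U$ as in the definition. Let $s$ be so large that $\sigma\leq s/2$ on a fixed collar of $\partial U$.

*Step 1: an auxiliary manifold.* Choose $i>j$ with $\{\sigma\leq s+10^4\}\subset\operatorname{int}M_i$. Let $\Gamma\neq\emptyset$ be the union of the boundaries of the massive components of $U\setminus M_i$. Let $U'$ be $U$ with the closures of these components removed. Then $U'$ is not massive.

For $l>i$ let $\Omega=\overline{U'}\cap M_l$. This is a compact connected domain whose boundary is the disjoint union of $\partial U$, $\Gamma$ and a possibly empty surface $F\subset\partial M_l$. We form $N$ by attaching $\Gamma\times[0,\infty)$ along $\Gamma$ and a handlebody along each component of $F$. We extend $g|_\Omega$ to a metric on $N$ that is a product far out on the cylinders. We also fix disjoint collars of $\Gamma$ and $F$ in $\Omega\cap\{\sigma>s+10^4\}$.

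Let $\theta:\mathbb R\to[0,1]$ be smooth with $\theta=1$ on $(-\infty,s]$, $\theta=0$ on $[s+10^4,\infty)$ and $|\theta'|\leq2\cdot10^{-4}$. For $\kappa\geq1$ define
$$k=\big(\theta(\sigma)+(1-\theta(\sigma))\kappa^{-1/5}\big)^{-5}\ \text{ on }\Omega,\qquad k=\kappa\ \text{ on }N\setminus\Omega .$$
On $\Omega$ we have $Q\geq P+k^2$ and, by Young's inequality,
$$|\nabla k|\leq10^{-3}k^{6/5}P^{2/5}\leq10^{-3}Q .$$
Hence (4.1) holds on $N$ for large $\kappa$. Let $h$ be the function from Lemma 4.1.

*Step 2: inequality (4.3) holds for large $\kappa$.* Let $t$ be a regular value. The surface $\Sigma_t$ is closed and orientable, so only spheres contribute positively to $\chi(\Sigma_t)$. No component of $\Sigma_t$ bounds a compact region in the interior of $N$, since $h$ would be constant there.

Consider first a sphere $S\subset\Sigma_t$ that misses the handlebodies. By compressing the cylinders into thin outer collars of $\Gamma$ we view $S$ as a sphere in $U$, where it separates. Each part of $U$ that was cut off is connected and has connected boundary. Therefore $S$ also separates $N$.

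Let $N_S$ be the side that does not contain $\partial N$. It is not relatively compact, so it contains the far part of a cylinder. Thus $D_S$ contains a massive component of $U\setminus M_i$ up to a compact set, and $D_S$ is massive. The maximum principle gives $h\leq t$ on $N_S$, so $N_S$ contains no other component of the regular level set $\Sigma_t$. A second sphere $S'$ of this kind would therefore give massive sets $D_S,D_{S'}$ with disjoint closures. By our assumption there is at most one such sphere.

Now let $S\subset\Sigma_t$ be a sphere that meets a handlebody. Closed surfaces in an open handlebody bound compact regions, so $S$ crosses the collar of $F$. Embed this collar isometrically in some $\mathbb R^q$. We use Simon's inequality [Sim, §1]: a surface $\Sigma$ that is properly embedded in a Euclidean ball of radius $\varrho$ and passes through its center satisfies
$$\varrho^{-2}|\Sigma|+\int_\Sigma|\vec H|^2\geq c>0 .$$
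For large $\kappa$ we have $|\vec H|^2\leq H^2+\kappa^2$ in the collar. There are at least $c'\kappa$ disjoint balls of radius $1/\kappa$ centered on $S$ in the middle third of the collar, with $c'>0$ independent of $S$ and $\kappa$. Hence $\int_S(H^2+k^2)\geq16\pi$ for large $\kappa$, uniformly in $t$ and $S$. This proves (4.3).

Lemma 4.2 now gives
$$\int_NQ|\nabla h|+\int_Nk\Delta h\leq C.\tag{5.1}$$
Here and below $C$ does not depend on $s$, $i$, $l$ and $\kappa$.

Let $N_s=N\setminus(\Omega\cap\{\sigma\leq s\})$. Put $\zeta=\min\{1,(2\sigma/s-1)_+\}$ on $\Omega$ and $\zeta=1$ elsewhere. Since $|\nabla\zeta|\leq2Q/s$, we obtain
$$\int_{N_s}\Delta h\leq\int_N\zeta\Delta h=-\int_N\langle\nabla\zeta,\nabla h\rangle\leq C/s.\tag{5.2}$$

*Step 3: a flux estimate.* Let $v=v_l\geq0$ solve $\Delta v=f(v)$ on $\Omega$ with $v=0$ on $\partial U\cup F$ and $v=1+\max_\Gamma y$ on $\Gamma$. Let $\xi:\Omega\to[0,1]$ be smooth, zero near $\Gamma$ and equal to one outside the collar of $\Gamma$. Neither function depends on $\kappa$. The divergence theorem for $\xi(v\nabla h-h\nabla v)$ gives
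$$\int_{\partial U}|\nabla v|\leq\int_\Omega\xi\big(v\Delta h-hf(v)\big)+\int_\Omega|\nabla\xi|\big(v|\nabla h|+h|\nabla v|\big).\tag{5.3}$$

On the collar of $\Gamma$ and on the cylinders we have $Q\geq\kappa^2$. By (5.1) the integral of $|\nabla h|$ over these sets is at most $C\kappa^{-2}$. As $h$ vanishes at infinity, integration along the axial lines shows that the integral of $h$ over the collar also tends to zero as $\kappa\to\infty$. So the last term in (5.3) tends to zero.

Where $\sigma\leq s$ we have $8\Delta h\leq h$, and the first integrand on the right of (5.3) is nonpositive. Elsewhere Young's inequality and $\Delta h\leq k^2h$ give
$$v\Delta h-hf(v)\leq Ch\,(\Delta h/h)^{5/4}\leq Ck^{1/2}\Delta h .$$
By (5.1), (5.2) and the Cauchy–Schwarz inequality, $\int_{N_s}k^{1/2}\Delta h\leq Cs^{-1/2}$. Letting $\kappa\to\infty$ we conclude
$$\int_{\partial U}|\nabla v_l|\leq Cs^{-1/2}.\tag{5.4}$$

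*Step 4: the contradiction.* As $l\to\infty$, the functions $v_l$ increase to a bounded solution $v_\infty$ on $\overline{U'}$ that satisfies (5.4). Since $f$ is superadditive, $(y-v_\infty)_+$, extended by zero outside $U'$, is a subsolution. The set $U'$ is not massive, so $v_\infty\geq y$ on $U'$.

Fix a small closed ball $B\subset U$ on which $y\geq b>0$, and $i_0>j$ with $B\subset\operatorname{int}M_{i_0}$. Let $v_*$ solve $\Delta v_*=f(v_*)$ on $(\overline U\cap M_{i_0})\setminus\operatorname{int}B$ with $v_*=b$ on $\partial B$ and $v_*=0$ on the rest of the boundary. For large $s$ we have $i>i_0$, and the maximum principle gives $v_\infty\geq v_*$. By Hopf's lemma,
$$0<\int_{\partial U}|\nabla v_*|\leq Cs^{-1/2}.$$
This is impossible for large $s$. ∎

*Proof of Theorem 3.1.* If $z\in\mathcal S(g)$, then $8\Delta z\geq z^5-z$, so $y=(z-1)_+$ satisfies $\Delta y\geq f(y)$. It remains to show that a massive $M$ contains a tree of spheres. Note that a sphere which does not separate a connected open set does not separate any larger one.

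*Case 1: for every $j$ some component of $M\setminus M_j$ contains a nonseparating sphere.* By König's lemma these components $U_j$ can be chosen nested. Inductively we find $j_1<j_2<\dots$, spheres $S_a$ and loops $\gamma_a$ crossing $S_a$ exactly once, with
$$S_a\cup\gamma_a\subset U_{j_a}\cap\operatorname{int}M_{j_{a+1}} .$$
The loops show that $U_{j_a}\setminus\bigcup_{b\geq a}S_b$ is connected. Label the spheres by words in order of increasing length and coorient them. We can then join the positive side of $S_a$ to the negative sides of its two successors by arcs in this connected set. The arcs form a locally finite family and are disjoint after a small perturbation. By Subsection 2.3 we obtain a tree of spheres.

*Case 2: for all large $j$ every sphere in $M\setminus M_j$ separates its component.* Lemma 5.1 provides a sphere $S_\emptyset$ that bounds a massive set $D_\emptyset$. Suppose that $S_\omega=\partial D_\omega$ has been constructed. Take a large $j>|\omega|$ with $S_\omega\subset\operatorname{int}M_j$ and a massive component $U\subset D_\omega$ of $M\setminus M_j$. Lemma 5.1 yields spheres $S_{\omega0},S_{\omega1}$ that bound massive sets $D_{\omega0},D_{\omega1}\subset U$ with disjoint closures. We join them to $S_\omega$ inside the connected set $D_\omega\setminus(\overline{D_{\omega0}}\cup\overline{D_{\omega1}})$. The resulting family is locally finite, and we again obtain a tree of spheres. ∎

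## 6. Manifolds on which uniqueness fails

In this section $\dim M=n\geq3$. The first lemma adapts the construction in [GIM] to the Yamabe flow.

**Lemma 6.1.** *Let $g$ be complete and stochastically incomplete with bounded scalar curvature. For some $T>0$ there is a continuum of Yamabe flows on $M\times[0,T]$ that start at $g$ and are uniformly equivalent to $g$.*

*Proof.* The equation for $u^{4/(n-2)}g$ reads
$$\partial_tu=(n-1)u^{-4/(n-2)}\Delta u-\tfrac{n-2}4u^{1-4/(n-2)}R .$$
For $\frac12\leq u\leq2$ the coefficient of $\Delta u$ is at least some $a>0$, and the last term has modulus at most some $b>0$. Let $T=1/(2b)$ and $\alpha\in[b,2b]$. Choose $z$ with $\Delta z=z$, $0<z\leq1$ and $\sup z=1$.

The function $1+\alpha t$ is a supersolution. For $\Lambda\geq\max\{3,6b/a\}$ the function
$$\max\{1-bt,\ 1+\alpha t-\Lambda(1-z)\}$$
is a subsolution. Indeed, where the second entry is the larger one we have $z\geq\frac12$, so its Laplacian is at least $\Lambda/2$.

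We solve the equation on $M_j$ with initial value $1$ and boundary value $1+\alpha t$. Local estimates give a smooth limit $u_\alpha$ between the two barriers. Since $\sup u_\alpha(t)=1+\alpha t$, these solutions are distinct. ∎

**Lemma 6.2.** *If $M$ carries a complete, stochastically incomplete metric with scalar curvature bounded below, then it carries one with bounded scalar curvature.*

*Proof.* We use Lohkamp's theorem [Loh, Theorem 1]. Let $O$ be open and relatively compact, and let $\phi$ be smooth with $\phi<R_g$ on $O$ and $\phi=R_g$ elsewhere. For every $\varepsilon>0$ there is a metric, arbitrarily $C^0$-close to $g$, that equals $g$ outside the $\varepsilon$-neighborhood of $O$ and has scalar curvature between $\phi-\varepsilon$ and $\phi$.

Let $g_0$ be the given metric, with $R_{g_0}>-b$ for some $b>0$, and put $M_0=\emptyset$. Suppose that $g_{j-1}$ has scalar curvature $R>-b$ on $M$ and $R<2$ on $M_{j-1}$. Choose a cutoff function $\xi$, compactly supported in $\{R>1\}\setminus M_{j-1}$, that equals $1$ on $\{R\geq2\}\cap M_j$. Lohkamp's theorem with $\phi=R-\xi(R-1)$ gives a metric $g_j$ with the same properties on $M_j$, and $g_j=g_{j-1}$ on $M_{j-1}$. The limit $g'$ has bounded scalar curvature. For any given continuous $\tau:M\to(0,\frac12]$ we can achieve $|g'-g_0|\leq\tau g_0$, so $g'$ is complete.

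Let $0<z\leq1$ solve $\Delta_{g_0}z=z$. Let $z_j$ solve $\Delta_{g'}z_j=z_j$ on $M_j$ with boundary value $z$. Then $0\leq z_j\leq1$. Testing both equations with $z_j-z$ shows
$$\|z_j-z\|^2_{W^{1,2}(M_j)}\leq C(n)\int_M\tau^2(|\nabla z|^2+z^2).$$
Choose $\tau$ so that the right side is smaller than $\frac14\|z\|_{L^2(M_1)}^2$. Then a subsequence of $(z_j)$ converges to a nontrivial bounded solution, and $g'$ is stochastically incomplete. ∎

**Lemma 6.3.** *If $n\geq4$, or if $n=3$ and $M$ contains a tree of spheres, then $M$ carries a complete, stochastically incomplete metric with scalar curvature bounded below.*

*Proof.* We use that every manifold has a complete metric of bounded geometry [Gre, MN].

*The case $n\geq4$.* Let $\gamma$ be a properly embedded smooth ray. A tubular neighborhood shows that $M\setminus\gamma$ is diffeomorphic to $M$. Take a metric $g_0$ of bounded geometry that is Euclidean near an interior point $p$ of $\gamma$, with $\gamma$ straight there.

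Whitney regularization of $\min\{1,\operatorname{dist}(\cdot,\gamma)\}$ gives a comparable smooth function $\delta$ on $M\setminus\gamma$ with $|\nabla\delta|+\delta|\Delta\delta|\leq C$. We can take $\delta=\operatorname{dist}(\cdot,\gamma)$ near $p$. The metric $\delta^{-2}g_0$ is complete, and its scalar curvature
$$\delta^2R_{g_0}+2(n-1)\delta\Delta\delta-n(n-1)|\nabla\delta|^2$$
is bounded. A small ball around $p$, with $\gamma$ removed, becomes the product of a hyperbolic half-plane and $\mathbb S^{n-2}$. There the metric is
$$dr^2+b(r)^2dx^2+a(r)^2g_{\mathbb S^{n-2}},\qquad r>0,\ x\in\mathbb R,$$
with $a=1$ and $b=\cosh r$.

We change $a$ and $b$ for $r\geq1$ so that $a=r^{-3}$ and $b=e^{r^3}$ for $r\geq2$. The metric remains complete. Its scalar curvature is $(n-2)(n-3)r^6+O(r^4)$ as $r\to\infty$, so it is bounded below. Moreover $\Delta(-1/r)\to3$. For large $r_0$ the bounded function $(1/r_0-1/r)_+$, extended by zero, therefore satisfies $\Delta y\geq y$.

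*The case $n=3$.* Let $\hat Y$ be $Y$ with its boundary spheres capped by balls. It is a connected sum of three-spheres along the binary tree. By [GL] it has a metric $g_0$ of positive scalar curvature in which the capped blocks have finitely many isometry types. The binary tree has a spectral gap, so the Poincaré inequality on pairs of adjacent blocks gives $\int|\nabla\phi|^2\geq c\int\phi^2$ for compactly supported $\phi$.

Choose a smooth $r\geq0$ with bounded gradient and Laplacian such that $\big|r-|\omega|\big|\leq1$ on the block $\omega$. Put $\varphi=(1+\varepsilon r)^{-1}$ and $g=\varphi^2g_0$. This metric is complete because the harmonic series diverges. For small $\varepsilon$ it has positive scalar curvature. The spectral gap, applied to $\varphi^{1/2}\phi$, then also gives
$$\int|\nabla\phi|_g^2\,d\mathrm{vol}_g=\int|\nabla\phi|_{g_0}^2\,d\mu\geq c'\int\phi^2\,d\mu,\qquad\mu=\varphi\,\mathrm{vol}_{g_0}.$$

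Let $G$ be the Green function of $g$ with a pole $o\in Y$. The function $\min\{G,t\}$ is a limit of compactly supported functions of energy $t$. Hence $\mu\{G>t\}\leq C/t$. We also have $\mathrm{vol}_g=\varphi^2\mu$ and $\mu\{r\leq\varrho\}\leq Ce^\varrho$. Splitting at $\varrho=\frac12\log(1/t)$ yields
$$\mathrm{vol}_g\{G>t\}\leq Ct^{-1/2}+\frac{C}{t\log^2t},\qquad0<t\leq\tfrac12 .$$
As $G$ is locally integrable and bounded away from its pole, $\int G\,d\mathrm{vol}_g<\infty$. So Brownian motion on $(\hat Y,g)$ started at $o$ has finite expected life-time.

Let $M'$ be $M\setminus\operatorname{int}Y$ with its boundary spheres capped. Equip each component with a complete metric with $R\geq-1$. We recover $M$ from $\hat Y\sqcup M'$ by connected sums at the centers $p_a\in\hat Y$ and $p_a'\in M'$ of corresponding caps. By [BD, Proposition 2.1] and [GL], these sums can be performed inside arbitrarily small balls, lowering the scalar curvature bound by at most one, with necks that contain a product cylinder of length one.

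We choose summable radii. The resulting metric is complete, because a curve of finite length crosses the cylinders only finitely often. Points are polar, so we can also arrange that Brownian motion on $\hat Y$ from $o$ avoids all the balls around the $p_a$ with probability at least $\frac12$. Then Brownian motion on $M$ explodes with positive probability. ∎

## 7. Applications

Let $M$ be an orientable three-manifold without a tree of spheres.

**Corollary 7.1 (Schwarz lemma).** *Let $g$ be complete with $R_g\geq-1$, and let $g'$ be conformal to $g$ with $R_{g'}\leq-1$. Then $g'\leq g$.*

*Proof.* If $g'=z^4g$, then $z\in\mathcal S(g)$, and Theorem 3.1 applies. ∎

**Corollary 7.2.** *Every conformal class on $M$ contains at most one complete metric of scalar curvature $-1$. Every conformal diffeomorphism of such a metric is an isometry.*

*Proof.* Apply Corollary 7.1 in both directions. ∎

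**Remark.** Results of this type go back to Yau [Yau]. Earlier versions need a bound on sectional curvature, Ricci curvature or volume growth, see [PRS]. Corollary 7.2 applies, for example, to the problem of Loewner and Nirenberg [LN] on any domain of $\mathbb S^3$ whose complement has countably many components.

## Appendix A. Local theory

The following facts are standard. We state them in dimension three and recall the arguments.

**Lemma A.1.** *The set $\mathcal S(g)$ has a largest element $\Phi$. It is smooth, solves $L\Phi+\Phi^5=0$, and is either zero or positive.*

*Proof.* Let $w>0$ solve the equation on a domain and let $z$ be a subsolution. In the metric $w^4g$ the quotient $y=z/w$ satisfies $8\Delta y\geq y^5-y$, so it has no interior maximum above $1$. This is a comparison principle.

The solutions on $M_j$ with constant boundary values increase with these values. By the Keller–Osserman bound they converge to a solution $\Phi_j$ that blows up on $\partial M_j$, cf. [LN]. The $\Phi_j$ decrease and dominate $\mathcal S(g)$. Their limit is $\Phi$, and the dichotomy follows from the strong maximum principle. ∎

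**Lemma A.2.** *Let $D$ be a compact smooth domain and let $u_0:D\to[\delta,1]$ be smooth and equal to $\delta>0$ near $\partial D$. Then (2.1) has a positive solution with initial value $u_0$ and boundary value $\delta$ that is continuous on $D\times[0,T]$ and smooth on $\operatorname{int}D\times[0,T]$. Positive solutions with this regularity satisfy the comparison principle.*

*Proof.* Let $b=\max_D|R|$ and let $\eta>0$ solve $8\Delta\eta=b\eta$ with $\eta=1$ on $\partial D$. Then $\delta\eta$ and $(1+bt)^{1/4}$ are lower and upper barriers. Between them the equation is uniformly parabolic, so [LSU, Chapter V] applies. Comparison follows from Kato's inequality and Gronwall's lemma for $\int_D(u_1^5-u_2^5)_+$. ∎
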